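\documentclass[a4paper,10pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\div}{\operatorname{div}}
\DeclareMathOperator{\sgn}{sgn}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Vir}{\mathcal{C}}
\newcommand{\Rem}{\mathcal{R}}
\newcommand{\Err}{\mathcal{E}}
\newcommand{\jx}{\langle x\rangle}

\title{\textbf{Absence of singular spectrum of Schr\"odinger operators\\
with Coulomb-type decay}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
Using the method of multipliers, we show that a Schr\"odinger operator
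in any dimension, whose bounded real potential satisfies
$\limsup_{|x|\to\infty}|x||V(x)|=A$, has purely absolutely continuous
spectrum above $4A^2/\pi^2$. Nothing is assumed about derivatives of the
potential, and the threshold is optimal. This gives the sharp form of
Kato's 1959 bound on embedded eigenvalues and extends the one-dimensional
theorems of Atkinson--Everitt and Remling to all dimensions.
\end{abstract}

\section{Introduction}

The Coulomb rate $|x|^{-1}$ is the borderline at which a decaying potential
becomes able to trap a quantum particle of positive energy. For potentials
decaying integrably faster, the positive spectrum is purely absolutely
continuous \cite{Agmon75,AH,Enss}. At the Coulomb rate itself, von Neumann
and Wigner \cite{vNW} found an embedded eigenvalue.

The basic result at the borderline is due to Kato \cite{Kato}:
if $A:=\limsup_{|x|\to\infty}|x||V(x)|$ is finite, then no eigenvalue
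exceeds~$A^2$. The theorem has been generalised and reproved many times
(see, \emph{e.g.}, \cite{Simon69,Agmon70,FS,AHK}), but in higher dimensions
the bound has stayed at~$A^2$ when only the size of~$V$ is known.
Much more is understood on the half-line. Atkinson and Everitt \cite{AE}
showed in 1978 that the optimal bound there is $4A^2/\pi^2$, and Remling
\cite{Remling} proved in 1998 that the spectrum is purely absolutely
continuous above this value. Both proofs use Pr\"ufer variables, which are
tied to ordinary differential equations; we refer to
\cite[Sec.~12]{SimonKato} for the history.

Two questions therefore remained in higher dimensions. What is the optimal
constant in Kato's theorem? Can there be singular continuous spectrum in the
region free of eigenvalues? To our knowledge, the second one was open even
for $V(x)=o(|x|^{-1})$. In this paper we answer both of them.

Our tool is the method of multipliers of Morawetz \cite{Morawetz}, in the
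form used by Cossetti and Krej\v{c}i\v{r}\'ik \cite{CK} for
non-self-adjoint Robin Laplacians (see also \cite{FKV}). Its key idea, which
originates with Eidus \cite{Eidus} and Ikebe and Saito \cite{IS}, is to
combine symmetric and anti-symmetric multipliers so that the outcome is a sum
of squares for the gauged function
\begin{equation}\label{uminus}
  u^-(x):=e^{-ik|x|}\,u(x),
\end{equation}
where $k^2$ is the energy. We apply this idea to wave packets instead of
eigenfunctions, with multipliers that expand at the classical speed.

Let $n\geq1$ and let $V\in L^\infty(\R^n;\R)$ satisfy
\begin{equation}\label{hyp}
  A:=\limsup_{|x|\to\infty}|x|\,|V(x)|<\infty .
\end{equation}
The operator $H:=-\Delta+V$ with domain $H^2(\R^n)$ is self-adjoint in
$L^2(\R^n)$ and its essential spectrum is $[0,\infty)$.
We begin with the eigenvalues.

\begin{theorem}\label{thm:ev}
Let $n\geq1$ and assume \eqref{hyp}. Then
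$\sigma_{\mathrm p}(H)\cap(4A^2/\pi^2,\infty)=\varnothing$.
\end{theorem}

Our main result excludes the rest of the singular spectrum as well.

\begin{theorem}\label{thm:ac}
Let $n\geq1$ and assume \eqref{hyp}. Then the spectrum of~$H$ in
$(4A^2/\pi^2,\infty)$ is purely absolutely continuous. In particular,
if $V(x)=o(|x|^{-1})$, it is purely absolutely continuous in $(0,\infty)$.
\end{theorem}

\begin{remark}\label{rem:sharp}
Both theorems are optimal. For every $n\geq1$ and $A>0$, the number
$4A^2/\pi^2$ is an eigenvalue for some potential satisfying \eqref{hyp};
see Section~\ref{sec:sharp}. It is also essential that $V$ is real.
Take a smooth nowhere vanishing function~$u$ equal to
$e^{ik|x|}|x|^{-n/2}/\log|x|$ for large~$|x|$. It is an eigenfunction with
eigenvalue~$k^2$ for the complex potential $V:=k^2+\Delta u/u$, which has $A=k$.
\end{remark}

Let us compare Theorem~\ref{thm:ac} with other results beyond the
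pointwise short-range class. The long-range theory \cite{IS} needs decay of
the radial derivative of~$V$, while the $L^p$ theory \cite{IoS,KT} stops at
$p=(n+1)/2$ and so misses the Coulomb rate. Mourre's theory \cite{Mourre,ABG}
needs more regularity of~$H$ with respect to the conjugate operator than
\eqref{hyp} provides. It has been adapted to potentials with prescribed
oscillations \cite{GJ}.

For slower decay, the \emph{presence} of absolutely continuous spectrum is the
subject of a problem of Simon \cite{Simon2000}. It has been obtained, for
instance, for potentials in divergence form \cite{Denisov04}, under conditions
on angular derivatives \cite{Perelman}, and for almost every coupling constant
\cite{Denisov08}. Results of this kind do not exclude singular spectrum.
Indeed, Kiselev \cite{Kiselev} showed on the half-line that singular continuous
spectrum can occur as soon as $|xV(x)|$ is allowed to grow, however slowly.
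He also showed that there it is entirely absent under \eqref{hyp}.
We make no claim about the interval $(0,4A^2/\pi^2)$ when $n\geq2$.

The constant $2/\pi$ enters through the following inequality of Bernstein
type, which takes the place of averaging over the Pr\"ufer angle.

\begin{proposition}\label{prop:B}
If the Fourier transform of $v\in L^2(\R)$ is supported in $[-K,K]$, then
\begin{equation}\label{Bernstein}
  \int_\R\big|(|v|^2)'\big|\leq\frac{4K}{\pi}\int_\R|v|^2 .
\end{equation}
\end{proposition}

The Cauchy--Schwarz inequality gives \eqref{Bernstein} with the constant~$2K$,
which leads to Kato's bound. We do not know a reference for
\eqref{Bernstein}, so we include a proof.

Theorem~\ref{thm:ac} is deduced from a quantitative propagation estimate.
It says that a wave packet of energy close to~$k^2$ stays near the sphere
$|x|=2kt$. From now on $r:=|x|$, and $\|\cdot\|$ is the norm of $L^2(\R^n)$.

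\begin{theorem}\label{thm:prop}
Assume \eqref{hyp} and let $\lambda_0>4A^2/\pi^2$. There exist an open interval
$I\ni\lambda_0$ and positive constants $C,m$ with the following property.
Let $k>0$, $k^2\in I$ and $0<h\leq1/4$. Let $\psi$ belong to the spectral
subspace of~$H$ for $[k^2-h^2,k^2+h^2]$ and suppose that
\begin{equation}\label{N}
  N:=\|\psi\|+h^4\|r\psi\|+h^2\|r(H-k^2)\psi\|<\infty .
\end{equation}
Then
\begin{equation}\label{propagation}
  \int_{\{|r-2kt|\geq kt\}}|e^{-itH}\psi|^2\leq C\,h^{1/5}N^2
  \qquad\text{for all}\quad t\geq h^{-m}.
\end{equation}
\end{theorem}

Section~\ref{sec:pre} lists the multiplier identities, and
Section~\ref{sec:proofs} derives the theorems from them.
Proposition~\ref{prop:B} is proved in Appendix~\ref{app:B}, and the identities
are justified in Appendix~\ref{app:id}.

\section{Preliminaries}\label{sec:pre}

Integrals without a domain are over~$\R^n$. We write $\jx:=(1+r^2)^{1/2}$,
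and we denote by $\partial_r$ and $\nabla_{\!\perp}$ the radial and tangential
parts of the gradient. The letters $c,C$ stand for positive constants that may
change from line to line. Our hypotheses give $|V|\leq C\jx^{-1}$ and
\begin{equation}\label{elliptic}
  \|v\|_{H^2}\leq C\big(\|v\|+\|(H-\lambda)v\|\big),
\end{equation}
uniformly for $\lambda$ in bounded sets. For $v\in H^1(\R^n)$ we introduce the
virial form and a remainder:
\begin{equation*}
  \Vir[v]:=2\int|\nabla v|^2+\int V\big(r\,\partial_r|v|^2+n|v|^2\big),
  \qquad
  \Rem[v]:=\int\frac{|v|^2+|\nabla v|^2}{\jx}.
\end{equation*}
The first lemma contains the stationary identities.

\begin{lemma}\label{lem:stat}
Let $v\in H^2(\R^n)$, $\lambda\in\R$ and $F:=(H-\lambda)v$.
If $rF\in L^2(\R^n)$, then
\begin{equation}\label{id:virial}
  \Vir[v]=\Re\int\bar F\,(2x\cdot\nabla v+nv).
\end{equation}
If also $rv\in L^2(\R^n)$, then $r|\nabla v|\in L^2(\R^n)$ and
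\begin{equation}\label{id:sym}
  \int\omega\,\big(|\nabla v|^2-\lambda|v|^2\big)
  =\Re\int\bar v\,\big(\omega F-\omega Vv-\nabla\omega\cdot\nabla v\big)
\end{equation}
for every real locally Lipschitz function~$\omega$ with $|\nabla\omega|\leq C\jx$.
\end{lemma}

Now let $u(t):=e^{-itH}\psi$. We recall the standard bound
\begin{equation}\label{moment}
  \|r\,e^{-itH}\psi\|\leq\|r\psi\|+C|t|\,\|\psi\|_{H^1},
  \qquad\psi\in H^2(\R^n).
\end{equation}
Given $k>0$ and $t>0$, we put
\begin{equation*}
  s:=\frac{r}{2kt},\qquad J:=\Im(\bar u\,\partial_ru),\qquad
  M_{f,g}(t):=\int f(s)\,|u|^2-\frac1k\int g(s)\,J .
\end{equation*}
The argument~$s$ of the weights will usually be omitted.

\begin{lemma}\label{lem:time}
Let $\psi$ have bounded spectral support with respect to~$H$, and let
$r\psi\in L^2(\R^n)$. Let $f,g\in C^1([0,\infty);\R)$ be such that
$|f'|\leq C(1+s)$, $g(0)=0$, and $g'$ is bounded and Lipschitz.
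Set $d:=g'+(n-1)g/s$. Then, for $t>0$,
\begin{equation}\label{id:time}
\begin{aligned}
  t\,\dot M_{f,g}={}&-\int\Big(sf'|u|^2-\frac{f'+sg'}{k}\,J
     +\frac{g'}{k^2}\,|\partial_ru|^2+\frac{g}{k^2s}\,|\nabla_{\!\perp}u|^2\Big)\\
  &-\frac1{2k^2}\int V\Big(\frac gs\,r\,\partial_r|u|^2+d\,|u|^2\Big)
   -\frac1{8k^3t}\int d'\,\partial_r|u|^2 .
\end{aligned}
\end{equation}
\end{lemma}

\begin{proof}[Idea of the proof of Lemmas~\ref{lem:stat} and~\ref{lem:time}]
The symmetric multipliers $\omega v$ and $fu$ give \eqref{id:sym} and the
terms of \eqref{id:time} containing~$f$. Everything else comes from the
anti-symmetric multiplier $2G\cdot\nabla+\div G$, with $G=x$ or
$G=g(s)\,x/r$. The details are in Appendix~\ref{app:id}.
\end{proof}

\begin{remark}
The form $\Vir$ is the commutator of~$H$ with the generator of dilations, so
Lemma~\ref{lem:Mourre} below is a Mourre estimate \cite{Mourre}.
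When $f'=sg'$, the quantity $M_{f,g}$ is a propagation observable of the kind
used by Graf \cite{Graf}. In scattering theory the contribution of the potential to $\dot M_{f,g}$
is integrable in time. Under \eqref{hyp} it is as large as the main term, and
the weight~$g$ has to be designed to absorb it.
\end{remark}

\section{Proofs}\label{sec:proofs}

\subsection{Positivity of the virial form}

We first transfer Proposition~\ref{prop:B} to the radial derivative of an
approximate solution.

\begin{lemma}\label{lem:radial}
For all $k,\varepsilon>0$ there is a constant~$C$ such that, for every
$v\in H^2(\R^n)$,
\begin{equation*}
  \int\big|\partial_r|v|^2\big|
  \leq\Big(\frac{4k}\pi+\varepsilon\Big)\|v\|^2+C\|(H-k^2)v\|^2+C\,\Rem[v].
\end{equation*}
\end{lemma}

\begin{proof}
Let $0<\delta<1$ and let $e$ be a unit vector. Write $v=v_\flat+v_\sharp$,
where $v_\flat$ is the part of~$v$ with frequencies $|\xi|\leq k+\delta$. Then
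$\|v_\flat\|_{H^1}\leq C\|v\|$ and
$\|v_\sharp\|_{H^1}\leq C_\delta\|(\Delta+k^2)v\|$.
We apply Proposition~\ref{prop:B} to~$v_\flat$ on almost every line parallel
to~$e$, and the Cauchy--Schwarz and Young inequalities to the terms
containing~$v_\sharp$. This gives
\begin{equation}\label{direction}
  \int\big|e\cdot\nabla|v|^2\big|
  \leq\Big(\frac{4k}\pi+2\delta\Big)\|v\|^2+C_\delta\|(\Delta+k^2)v\|^2 .
\end{equation}

Choose finitely many smooth real functions with $\sum_{j\geq0}\zeta_j^2=1$
as follows. The function $\zeta_0$ has compact support. For $j\geq1$, the
function $\zeta_j$ is homogeneous of degree zero for large~$r$ and is supported
where $|x/r-e_j|\leq\delta$, for some unit vector~$e_j$.
Set $v_j:=\zeta_jv$. Since $V$, $\nabla\zeta_j$ and $\Delta\zeta_j$ are
$O(\jx^{-1})$, we have
\begin{equation*}
  \sum_j\|(\Delta+k^2)v_j\|^2\leq2\|(H-k^2)v\|^2+C_\delta\,\Rem[v],
  \qquad
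  \int\big|\partial_r|v_0|^2\big|\leq C_\delta\,\Rem[v].
\end{equation*}
For $j\geq1$, replacing $\partial_r$ by $e_j\cdot\nabla$ in
$\int|\partial_r|v_j|^2|$ costs at most
\begin{equation*}
  2\delta\,\|v_j\|\,\|\nabla v_j\|
  \leq C\delta\,\big(\|v_j\|^2+\|(\Delta+k^2)v_j\|^2\big),
\end{equation*}
where $C$ depends only on~$k$. As $|v|^2=\sum_j|v_j|^2$, it remains to apply
\eqref{direction} to each~$v_j$ with $j\geq1$, to sum, and to take $\delta$ small.
\end{proof}

\begin{lemma}\label{lem:Mourre}
Let $\lambda>4A^2/\pi^2$. There are constants $c,C$ such that, for every
$v\in H^2(\R^n)$,
\begin{equation}\label{Mourre}
  \Vir[v]\geq c\,\|v\|^2-C\|(H-\lambda)v\|^2-C\,\Rem[v].
\end{equation}
\end{lemma}

\begin{proof}
Let $k:=\sqrt\lambda$ and $\varepsilon>0$. We have
$r|V|\leq A+\varepsilon+C_\varepsilon\jx^{-1}$ and
\begin{equation*}
  \|\nabla v\|^2=k^2\|v\|^2+\int\bar v\,(H-\lambda)v-\int V|v|^2
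  \geq(k^2-\varepsilon)\|v\|^2-C_\varepsilon\|(H-\lambda)v\|^2-C\,\Rem[v].
\end{equation*}
By Lemma~\ref{lem:radial}, inequality \eqref{Mourre} holds with
$c=2(k^2-\varepsilon)-(A+\varepsilon)(4k/\pi+\varepsilon)$.
This is positive for small~$\varepsilon$, because $k>2A/\pi$.
\end{proof}

\subsection{Point spectrum: Proof of Theorem~\ref{thm:ev}}

Suppose that $Hu=\lambda u$ with $u\in H^2(\R^n)$ and $\lambda>4A^2/\pi^2$.
Given Lemma~\ref{lem:Mourre}, the argument is classical. The first step follows
Froese and Herbst \cite{FH}, and the second follows \cite[Sec.~14.7]{Hormander}.

\subsubsection*{$\bullet$ Polynomial decay.}
Fix $\tau>0$. For $0<\delta<1$, let
\begin{equation*}
  \Phi:=\frac\tau2\log\frac{1+r^2}{1+\delta r^2},
  \qquad v:=e^\Phi u\in H^2(\R^n).
\end{equation*}
Then $\nabla\Phi=\varphi\,x$ with $0\leq\varphi\leq\tau\jx^{-2}$, and
$|\Delta\Phi|\leq C\jx^{-2}$. All constants in this step are independent
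of~$\delta$. The function
\begin{equation*}
  F:=(H-\lambda)v=-2\varphi\,x\cdot\nabla v+\big(|\nabla\Phi|^2-\Delta\Phi\big)v
\end{equation*}
satisfies $rF\in L^2(\R^n)$ and $\|F\|^2\leq C\,\Rem[v]$.
Identity \eqref{id:virial} gives
\begin{equation*}
  \Vir[v]\leq-4\int\varphi\,|x\cdot\nabla v|^2+C\,\Rem[v]\leq C\,\Rem[v].
\end{equation*}
By \eqref{Mourre} and \eqref{elliptic}, it follows that
$\|v\|_{H^1}^2\leq C\,\Rem[v]$. The part of $\Rem[v]$ outside a large fixed
ball is absorbed by the left-hand side, and the part inside is bounded
uniformly in~$\delta$. Letting $\delta\to0$, we get $\jx^\tau u\in H^1(\R^n)$
for every~$\tau$.

\subsubsection*{$\bullet$ Vanishing.}
Let $\rho>0$ and let $\zeta$ be smooth, equal to zero near the origin and to one
for $r\geq\rho$. Put $v:=r^\tau\zeta u$ and
$\Lambda v:=x\cdot\nabla v+\frac{n-2}2v$. Then
\begin{equation*}
  r^\tau(-\Delta-\lambda)(\zeta u)
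  =-\Delta v-\lambda v-\tau^2r^{-2}v+2\tau r^{-2}\Lambda v .
\end{equation*}
We multiply by $\overline{\Lambda v}$, integrate and take the real part.
The previous step justifies integration by parts, and the terms $\Delta v$ and
$r^{-2}v$ contribute zero. Hence
\begin{equation*}
  \lambda\|v\|^2+2\tau\|r^{-1}\Lambda v\|^2
  \leq\|r^{\tau+1}(\Delta+\lambda)(\zeta u)\|\,\|r^{-1}\Lambda v\|,
\end{equation*}
and consequently
\begin{equation*}
  8\tau\lambda\,\|r^\tau\zeta u\|^2
  \leq\|r^{\tau+1}(\Delta+\lambda)(\zeta u)\|^2
  \leq2\|rV\|_{L^\infty}^2\|r^\tau\zeta u\|^2+C\rho^{2\tau},
\end{equation*}
with $C$ independent of~$\tau$. Thus $\|(r/\rho)^\tau\zeta u\|$ stays bounded as
$\tau\to\infty$, so $u=0$ for $r>\rho$. Since $\rho$ is arbitrary, $u=0$.
\qed

\subsection{Propagation: Auxiliary results}

Theorem~\ref{thm:ev} lets us remove the remainder from \eqref{Mourre}.

\begin{lemma}\label{lem:strict}
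Let $\lambda_0>4A^2/\pi^2$. There exist a bounded open interval $I\ni\lambda_0$
with $\inf I>4A^2/\pi^2$ and constants $c,C$ such that
\begin{equation}\label{strict}
  \Vir[v]\geq c\,\|v\|^2-C\|(H-\lambda)v\|^2
  \qquad\text{for all}\quad\lambda\in I,\quad v\in H^2(\R^n).
\end{equation}
\end{lemma}

\begin{proof}
We claim that
$\Rem[v]\leq\varepsilon\|v\|^2+C_\varepsilon\|(H-\lambda_0)v\|^2$
for every $\varepsilon>0$. Otherwise there is a sequence with $\Rem[v_j]=1$,
$\|v_j\|^2\leq1/\varepsilon$ and $(H-\lambda_0)v_j\to0$. It is bounded in
$H^2(\R^n)$ by \eqref{elliptic}, and its weak limit points vanish by
Theorem~\ref{thm:ev}. Rellich's compactness theorem then gives $\Rem[v_j]\to0$,
a contradiction.

The claim and Lemma~\ref{lem:Mourre} give \eqref{strict} for $\lambda=\lambda_0$.
It extends to nearby~$\lambda$ because
$\|(H-\lambda_0)v\|\leq\|(H-\lambda)v\|+|\lambda-\lambda_0|\,\|v\|$.
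\end{proof}

We now choose the main multiplier. For $0<h\leq1/4$, set $s_*:=\sqrt{1-h}$ and
\begin{equation}\label{g}
  g(s):=
  \begin{cases}
    s^2(1-s^2)^{-4/5}, & 0\leq s\leq s_*,\\
    g(s_*)+g'(s_*)(s-s_*), & s>s_*.
  \end{cases}
\end{equation}
This function is convex and of class~$C^1$. What matters about the exponent
is that $\pi/4<4/5<1$. We also define
\begin{equation*}
  b(s):=\int_s^1(1-y)\,g'(y)\,dy,\qquad
  p:=\frac{1+s^2}2\,g',\qquad q:=\frac{1-s^2}2\,g' .
\end{equation*}

\begin{lemma}\label{lem:weights}
The following hold on $(0,\infty)$, with constants independent of~$h$:
\begin{gather}
  0\leq\frac gs\leq g'\leq2h^{-9/5}\min\{s,1\},\qquad
  |g''|+|(g/s)'|\leq Ch^{-14/5},\label{w1}\\
  \frac gs\leq\frac54\,|q|+4h\,g'\,\mathbf 1_{\{s>s_*\}},\qquad
  \frac gs-q\geq\frac{\min\{s,1\}}{10}\,g,\label{w2}\\
  0\leq b\leq\frac{C}{\min\{s,1\}}\,\frac{q^2}p,\qquad
  b\leq C\ \text{ if }s\leq1,\qquad
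  b\geq c\ \text{ if }|s-1|\geq\tfrac12 .\label{w3}
\end{gather}
\end{lemma}

\begin{proof}
For $s\leq s_*$ one computes
\begin{equation}\label{gprime}
  g'=2s\Big(1-\frac{s^2}5\Big)(1-s^2)^{-9/5},
  \qquad
  q=\Big(1-\frac{s^2}5\Big)\frac gs .
\end{equation}
Together with convexity and the formula $g(s)/s=\int_0^1g'(sy)\,dy$, this gives
\eqref{w1}. It also gives \eqref{w2} for $s\leq s_*$.

For $s>s_*$ we have $g=(s-s_1)\,g'$, where $s_1:=s_*-g(s_*)/g'(s_*)$ lies in
$[1-2h,1]$. Therefore
\begin{equation*}
  \frac{g}{sg'}\leq\frac{s-1+2h}{s}\leq\frac{|1-s^2|}2+4h,
\end{equation*}
which is the first inequality of \eqref{w2}. On $[s_*,1]$ the function~$q$
decreases and $g/s$ increases, so $g/s-q\geq s_*^2\,g/(5s)\geq g/10$.
For $s\geq1$ the inequality $g'\geq g/s$ gives
$g/s-q\geq(1+s^2)\,g/(2s)\geq g$.

Finally, $b\geq0$ and $q^2/p\geq\frac12(1-s)^2g'$. The last expression
equals~$b$ for $s\geq s_*$, and it is at least $c\,s(1-s)^{1/5}$ for $s\leq s_*$.
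On $(0,1)$ we have $g'\leq2(1-s)^{-9/5}$, hence $b\leq10(1-s)^{1/5}$.
If $|s-1|\geq1/2$, convexity gives $b\geq g'(1/2)/8$. This proves \eqref{w3}.
\end{proof}

\subsection{Propagation: Proof of Theorem~\ref{thm:prop}}

Take $I$ from Lemma~\ref{lem:strict}. Since $\inf I>4A^2/\pi^2$, there is a
radius~$R$ such that
\begin{equation}\label{Vbound}
  r|V|\leq\frac\pi2\,k\qquad\text{whenever}\quad r\geq R,\quad k^2\in I .
\end{equation}
Let $u:=e^{-itH}\psi$, $\Err:=h^{1/5}N^2$ and $t\geq t_0:=h^{-4}$.
The constants below do not depend on $k$, $h$, $\psi$ or~$t$.

Applying \eqref{moment} to $\psi$ and to $(H-k^2)\psi$, and using \eqref{elliptic}
and the spectral localisation, we obtain
\begin{equation}\label{apriori}
  \|(1+s)u\|+\|\nabla u\|\leq CN,\qquad
  \|(1+s)(H-k^2)u\|\leq Ch^2N .
\end{equation}
Let $\omega$ be either $g(s)$ or $q(s)$. By \eqref{w1},
$|\omega|\leq Ch^{-9/5}s(1+s)$ and $|\nabla\omega|\leq Ch^{-14/5}(1+s)/t$.
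Moreover, $s|V|\leq C/t$. Hence \eqref{id:sym} and \eqref{apriori} give
\begin{equation}\label{shell}
  \Big|\int\omega\,\big(|\nabla u|^2-k^2|u|^2\big)\Big|
  \leq C\Big(h^{1/5}+\frac{h^{-14/5}}t\Big)N^2\leq C\Err,
  \qquad\omega\in\{g,q\}.
\end{equation}

\subsubsection*{$\bullet$ The exterior multiplier.}
Let $f:=b+g$, so that $f'=sg'$, and put $M_1:=M_{f,g}$. The gauged function
\eqref{uminus} satisfies $|\nabla u^-|^2=|\nabla u|^2+k^2|u|^2-2kJ$.
Thus \eqref{shell} with $\omega=g$ yields
\begin{equation}\label{M1}
  M_1=\int\Big(b\,|u|^2+\frac g{2k^2}\,|\nabla u^-|^2\Big)+O(\Err).
\end{equation}

To complete the square in \eqref{id:time}, we let the wave number of the gauge
depend on the position. Define
\begin{equation*}
  \kappa:=\frac{2s}{1+s^2}\in[0,1],\qquad
  w:=\frac1k\,\partial_ru-i\kappa u,
\end{equation*}
and
\begin{equation*}
  \beta:=p\,|w|^2+\frac{q^2}p\,|u|^2
        +\frac1{k^2}\Big(\frac gs-q\Big)|\nabla_{\!\perp}u|^2,
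  \qquad B:=\int\beta .
\end{equation*}
All three terms of~$\beta$ are non-negative by \eqref{w2}. The relations
$p+q=g'$, $p-q=s^2g'$, $p\kappa=sg'$ and $p(1-\kappa^2)=q^2/p$ give the
pointwise identity
\begin{equation}\label{square}
  s^2g'|u|^2-\frac{2sg'}k\,J+\frac{g'}{k^2}\,|\partial_ru|^2
  +\frac g{k^2s}\,|\nabla_{\!\perp}u|^2
  =\beta+\frac q{k^2}\big(|\nabla u|^2-k^2|u|^2\big).
\end{equation}
By \eqref{shell} with $\omega=q$, the first line of \eqref{id:time} is therefore
$-B+O(\Err)$.

By \eqref{w1}, we have $|Vd|+|d'|/t\leq Ch^{-14/5}/t$. In the ball $r\leq R$ we
also have $r|V|g/s\leq Ch^{-9/5}/t$. The corresponding terms of \eqref{id:time}
are thus $O(\Err)$.

The remaining term is the critical one. It is insensitive to the gauge, because
$\partial_r|u|^2=2k\Re(\bar uw)$. For $r\geq R$, estimates \eqref{Vbound} and
\eqref{w2} give
\begin{equation*}
  \frac{r|V|}{2k^2}\,\frac gs\,\big|\partial_r|u|^2\big|
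  \leq\frac\pi2\,\frac gs\,|u||w|
  \leq\frac{5\pi}{16}\cdot2|q||u||w|+2\pi h\,g'\,|u||w| .
\end{equation*}
Here $2|q||u||w|\leq\beta$ and $5\pi/16<1$. Since $g'\leq2p$ and
$h^2g'\leq2h^{1/5}$, the last term is at most
$\varepsilon\beta+C_\varepsilon h^{1/5}|u|^2$ for any $\varepsilon>0$.
We conclude that
\begin{equation}\label{dM1}
  t\,\dot M_1\leq-cB+C\Err .
\end{equation}

\subsubsection*{$\bullet$ The interior multiplier.}
The density $\beta$ degenerates at $s=0$, and there we use
Lemma~\ref{lem:strict}. Let $0<s_0\leq1/4$ and let
$\vartheta\colon[0,\infty)\to[0,1]$ be smooth, equal to one on $[0,s_0]$ and to
zero on $[2s_0,\infty)$. Put
\begin{equation*}
  v:=\vartheta(s)\,u,\qquad M_0:=M_{0,\,s\vartheta^2}.
\end{equation*}
In the region $s<s_0$, the integrand on the right-hand side of \eqref{id:time}
is $sJ/k$ plus the integrand of $-\Vir[v]/(2k^2)$. Both vanish for $s>2s_0$.
Therefore
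\begin{equation*}
  t\,\dot M_0\leq-\frac{\Vir[v]}{2k^2}+\frac{s_0}k\,\|v\|\,\|\nabla v\|
  +C_{s_0}\int_{\{s_0\leq s\leq2s_0\}}\big(|u|^2+|\nabla u|^2\big).
\end{equation*}
By \eqref{strict} and \eqref{elliptic}, we can fix $s_0$ so small that the sum of
the first two terms is at most $-c\|v\|^2+C\|(H-k^2)v\|^2$.
From now on the constants may depend on this~$s_0$.

The derivatives of $\vartheta(s)$ with respect to~$x$ are $O(1/t)$, so
\eqref{apriori} and \eqref{elliptic} give
\begin{equation}\label{vH1}
  \|(H-k^2)v\|^2\leq C\Err,\qquad
  |M_0|\leq C\|v\|_{H^1}^2\leq C\big(\|v\|^2+\Err\big).
\end{equation}
On $[s_0,2s_0]$ the three coefficients of~$\beta$ are bounded below by a positive
constant, by \eqref{gprime}. Hence $|u|^2+|\nabla u|^2\leq C\beta$ there, and
\begin{equation}\label{dM0}
  t\,\dot M_0\leq-c\,\|v\|^2+CB+C\Err .
\end{equation}

\subsubsection*{$\bullet$ Combination of the two multipliers.}
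Set $M:=LM_1+M_0$ with a large constant~$L$. By \eqref{dM1} and \eqref{dM0},
\begin{equation}\label{dM}
  t\,\dot M\leq-c\,\big(B+\|v\|^2\big)+C\Err .
\end{equation}
Since $v$ is supported in $\{s\leq1/2\}$, estimates \eqref{M1}, \eqref{w3} and
\eqref{vH1} show that, for $L$ large enough,
\begin{equation}\label{Mlower}
  M\geq\int_{\{|s-1|\geq1/2\}}|u|^2-C\Err .
\end{equation}

For an upper bound on~$M$, we use $g\leq sg'\leq p$ and
$(1-\kappa)^2\leq1-\kappa^2$ to get
\begin{equation*}
  \frac g{k^2}\,|\partial_ru^-|^2=g\,|w-i(1-\kappa)u|^2
  \leq2p\,|w|^2+\frac{2q^2}p\,|u|^2 .
\end{equation*}
In view of \eqref{w2} and \eqref{w3}, the integrand of \eqref{M1} is thus at most
$C\beta$ for $s\geq s_0$. For $s<s_0$ it is at most $C(|v|^2+|\nabla v|^2)$.
With \eqref{vH1}, this gives $M\leq C(B+\|v\|^2+\Err)$.

Inequality \eqref{dM} now becomes $t\dot M\leq-\sigma M+C\Err$ with a constant
$\sigma>0$. Moreover, $M(t_0)\leq Ch^{-9/5}N^2$ by the definition of $M_{f,g}$,
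\eqref{w1} and \eqref{apriori}. Integrating, we find
\begin{equation*}
  M(t)\leq C\,(t_0/t)^\sigma h^{-9/5}N^2+C\Err .
\end{equation*}
The right-hand side is at most $C\Err$ for $t\geq h^{-m}$, where $m:=4+2/\sigma$.
Then \eqref{propagation} follows from \eqref{Mlower}.
\qed

\subsection{Continuous spectrum: Proof of Theorem~\ref{thm:ac}}

By Theorem~\ref{thm:prop}, a wave packet occupies almost disjoint regions at
well-separated times. We turn this into an $L^1$ bound for the fine-scale
components of the spectral measure.

Let $\lambda_0>4A^2/\pi^2$ and take $I$ and~$m$ from Theorem~\ref{thm:prop}.
Let $\varphi\in C_0^\infty(\R^n)$ and $\chi\in C_0^\infty(I;\R)$, and let $\mu$ be
the spectral measure of $\chi(H)\varphi$. Such vectors are dense in the spectral
subspace for~$I$, so it suffices to prove that $\mu$ is absolutely continuous.

Fix non-negative functions $\phi_1\in C_0^\infty((1,2))$ and
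$\phi_2\in C_0^\infty((6,7))$, and set
\begin{equation*}
  \phi(t):=\int_\R\phi_1(y)\,\phi_2(t+y)\,dy,\qquad
  \Theta_T(\lambda):=\int_\R\phi(t/T)\,e^{it\lambda}\,dt .
\end{equation*}
The function $\phi$ is supported in $[4,6]$, and we normalise so that
$\int_0^\infty\phi(t)\,dt/t=1$. We claim that
\begin{equation}\label{L1}
  \|\Theta_T*\mu\|_{L^1(\R)}\leq C\,T^{-1/(10m)}
  \qquad\text{for all}\quad T\geq T_0,
\end{equation}
with some $T_0>0$. To prove it, put $h:=T^{-1/m}$.

\subsubsection*{$\bullet$ Decomposition in energy.}
Choose $\eta\in C_0^\infty((-1,1);\R)$ with $\sum_{j\in\mathbb Z}\eta(\cdot-j)^2=1$,
and let
\begin{equation*}
  \chi_j(\lambda):=\chi(\lambda)\,\eta(\lambda/h^2-j),\qquad
  \psi_j:=\chi_j(H)\varphi .
\end{equation*}
Only $O(h^{-2})$ of the functions $\chi_j$ are non-zero. For these,
$k_j^2:=jh^2$ belongs to~$I$ once $T$ is large. The spectral measures~$\mu_j$ of
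the vectors~$\psi_j$ add up to~$\mu$.

In the variable $\lambda/h^2-j$, the functions $\chi_j$ and
$h^{-2}(\lambda-k_j^2)\chi_j$ are supported in $[-1,1]$, and each of their
derivatives is bounded uniformly in $j$ and~$h$. Fourier inversion and
\eqref{moment} therefore give $\|r\psi_j\|\leq Ch^{-2}$ and
$\|r(H-k_j^2)\psi_j\|\leq C$. So the numbers \eqref{N} satisfy
\begin{equation}\label{sumN}
  N_j\leq\|\psi_j\|+Ch^2,\qquad\sum_jN_j^2\leq C .
\end{equation}

\subsubsection*{$\bullet$ Separation in space.}
Fix $j$ and define
\begin{equation*}
  U_l(\lambda):=\int_\R\phi_l(t/T)\,e^{it\lambda}\,e^{-itH}\psi_j\,dt,
  \qquad l=1,2 .
\end{equation*}
By the spectral theorem,
\begin{equation}\label{bilinear}
  (\Theta_T*\mu_j)(\lambda)=\frac1T\int\overline{U_1(\lambda)}\,U_2(\lambda)\,dx .
\end{equation}
Let $\Omega:=\{r\leq6k_jT\}$. If $T\leq t\leq2T$, then $r\geq3k_jt$
outside~$\Omega$. If $t\geq6T$, then $r\leq k_jt$ in~$\Omega$.
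Plancherel's theorem in~$t$ and \eqref{propagation} give
\begin{equation*}
  \|U_1\|^2_{L^2(\R\times\Omega^c)}+\|U_2\|^2_{L^2(\R\times\Omega)}
  \leq CTh^{1/5}N_j^2,
  \qquad
  \|U_l\|^2_{L^2(\R\times\R^n)}\leq CTN_j^2 .
\end{equation*}
We split the integral \eqref{bilinear} into $\Omega$ and~$\Omega^c$ and apply the
Cauchy--Schwarz inequality in $(\lambda,x)$ to each part. The result is
$\|\Theta_T*\mu_j\|_{L^1(\R)}\leq Ch^{1/10}N_j^2$.
Summing with the help of \eqref{sumN}, we obtain \eqref{L1}.

\subsubsection*{$\bullet$ Reconstruction of the measure.}
We finish with Calder\'on's reproducing formula. By \eqref{L1}, the integral
\begin{equation*}
  \varrho:=\frac1\pi\int_{T_0}^\infty\Re(\Theta_T*\mu)\,\frac{dT}T
\end{equation*}
converges in $L^1(\R)$. With the convention
$\hat\mu(t):=\int e^{-it\lambda}\,d\mu(\lambda)$, we have
\begin{equation*}
  \hat\varrho(t)=\hat\mu(t)\int_{T_0}^\infty\phi(|t|/T)\,\frac{dT}T=\hat\mu(t)
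  \qquad\text{for}\quad|t|\geq6T_0 .
\end{equation*}
The finite measure $\mu-\varrho\,d\lambda$ has a compactly supported Fourier
transform, so it has a smooth density. Hence $\mu$ is absolutely continuous.
\qed

\subsection{Optimality of the threshold}\label{sec:sharp}

The example announced in Remark~\ref{rem:sharp} is a radial version of the
square-wave potential of Atkinson and Everitt \cite{AE}, with a logarithmic
correction to reach the endpoint (\emph{cf.}~\cite{Liu}).
Let $k:=2A/\pi$ and $a(r):=\frac\pi2(1+2/\log r)$. On $[r_0,\infty)$ consider
\begin{equation*}
  \theta'=k+\frac ar\,\sgn(\sin2\theta)\sin^2\theta,
  \qquad
  \frac{\rho'}\rho=-\frac a{2r}\,|\sin2\theta| .
\end{equation*}
For large~$r_0$ one has $\theta'\geq k/2$, so the system can be solved
successively between the zeros of $\sin2\theta$. The function
$y:=\rho\sin\theta$ satisfies $y'=k\rho\cos\theta$ and $-y''+Wy=k^2y$, where
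$W:=-k\,a\sgn(\sin2\theta)/r$.

Let $\Gamma$ be a periodic primitive of $|\sin2\theta|-2/\pi$ with respect
to~$\theta$. Then $|\sin2\theta|=2/\pi+k^{-1}\frac{d}{dr}\Gamma(\theta)+O(1/r)$, and
an integration by parts gives $\rho^2\leq C/(r\log^2r)$.

Set $V:=0$ for $r<r_0$ and $V:=W-(n-1)(n-3)/(4r^2)$ for $r\geq r_0$. Choose
$\rho(r_0)$ and $\theta(r_0)$ so that $r^{-(n-1)/2}y$ is a $C^1$ continuation of a
non-zero regular radial solution of $-\Delta u=k^2u$ in the ball. We obtain an
eigenfunction of~$H$ with eigenvalue $k^2=4A^2/\pi^2$, and
$\limsup_{r\to\infty}r|V|=\pi k/2=A$.

\appendix

\section{The Bernstein-type inequality: Proof of Proposition~\ref{prop:B}}\label{app:B}

We write $\mathsf m(\cdot)$ for the mean value of a periodic function.
We show that every non-negative trigonometric polynomial~$P$, of any period,
with frequencies in $[-2K,2K]$ satisfies
\begin{equation}\label{periodic}
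  \mathsf m(|P'|)\leq\frac{4K}\pi\,\mathsf m(P).
\end{equation}
This implies \eqref{Bernstein}. Indeed, $F:=|v|^2$ belongs to $W^{1,1}(\R)$ and
its Fourier transform is supported in $[-2K,2K]$. Applying \eqref{periodic} to
$\sum_{j\in\mathbb Z}F(\cdot+jL)$, we get
\begin{equation*}
  \int_{\{|x|<L/2\}}|F'|-\int_{\{|x|>L/2\}}|F'|\leq\frac{4K}\pi\int_\R F,
\end{equation*}
and we let $L\to\infty$.

\subsubsection*{$\bullet$ Reduction to real zeros.}
The non-negative $2\pi$-periodic trigonometric polynomials of degree at most
$N\geq1$ and mean one form a compact convex set. The convex functional
$\mathsf m(|P'|)$ attains its maximum at an extreme point~$P$.

Such a point has $2N$ real zeros per period, counted with multiplicity.
Suppose that it had only $2l<2N$. Then $P=P_0Q$, where
$P_0=\prod_{j=1}^l\sin^2\frac{x-x_j}2$ and $Q$ is strictly positive of degree at
most $N-l$. Take a real $Q_1\neq0$ of degree at most one with
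$\mathsf m(P_0Q_1)=0$. Both polynomials $P\pm\varepsilon P_0Q_1$ belong to the set
for small~$\varepsilon$, contrary to extremality.

After rescaling, it is therefore enough to prove \eqref{periodic} for $K=1$ and
\begin{equation*}
  P=u^2,\qquad u(x):=\prod_{j=1}^N\sin\frac{x-x_j}N,\qquad x_j\in\R .
\end{equation*}
By continuity we may assume that the zeros of~$u$ are simple.

\subsubsection*{$\bullet$ A non-negative density.}
Let $D:=-i\,d/dx$ and $\Pi:=u^2-u'^2-|D|P$. Writing
$u=\sum_\xi a_\xi e^{i\xi x}$ with $|\xi|\leq1$, we have
\begin{equation*}
  \Pi(x)=\sum_{\xi,\eta}\big(1-\xi\eta-|\xi-\eta|\big)\,
  a_\xi e^{i\xi x}\,\overline{a_\eta e^{i\eta x}} .
\end{equation*}
The kernel is positive semidefinite, because
\begin{equation*}
  1-\xi\eta-|\xi-\eta|
  =\frac12\int_{-1}^1\big(\sgn(\xi-y)-\xi\big)\big(\sgn(\eta-y)-\eta\big)\,dy .
\end{equation*}
Hence $\Pi\geq0$. Also $\mathsf m(\Pi)=\mathsf m(u^2-u'^2)$.

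\subsubsection*{$\bullet$ Averaging of the phase.}
In the spirit of de Bruijn's proof of integral inequalities for polynomials with
restricted zeros \cite{deBruijn}, we introduce
\begin{equation*}
  S:=\frac{u-iu'}{u+iu'},\qquad E:=u^2+u'^2 .
\end{equation*}
The function $u'/u=N^{-1}\sum_j\cot\frac{x-x_j}N$ has negative imaginary part in
the upper half-plane. So $S$ is periodic, holomorphic and bounded there.
It is continuous up to the real line, where $|S|=1$. Consequently, all its
powers have only non-negative frequencies.

Now $ES=(u-iu')^2=\Pi+(D+|D|)P$, and the last term has only strictly positive
frequencies. It follows that
\begin{equation}\label{moments}
  |\mathsf m(ES^j)|=|\mathsf m(\Pi S^{j-1})|\leq\mathsf m(\Pi),\qquad j\geq1 .
\end{equation}
The Fourier series of $|\sin|$ gives
\begin{equation*}
  |P'|=E\,|\Im S|
  =\frac2\pi\,E\,\Big(1-\sum_{l=1}^\infty\frac2{4l^2-1}\,\Re S^{2l}\Big).
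\end{equation*}
Since $\sum_{l\geq1}2/(4l^2-1)=1$, estimate \eqref{moments} yields
\begin{equation*}
  \mathsf m(|P'|)\leq\frac2\pi\big(\mathsf m(E)+\mathsf m(\Pi)\big)
  =\frac4\pi\,\mathsf m(u^2),
\end{equation*}
which is \eqref{periodic} with $K=1$.
\qed

\section{Multiplier identities: Proof of Lemmas~\ref{lem:stat} and~\ref{lem:time}}\label{app:id}

Let $\xi_R:=\xi(\cdot/R)$, where $\xi\in C_0^\infty(\R^n;[0,1])$ equals one near
the origin. For $v\in H^2(\R^n)$, $\lambda\in\R$ and a compactly supported real
vector field $G\in W^{2,\infty}$, integration by parts gives
\begin{multline}\label{master}
  \Re\int\overline{(H-\lambda)v}\,\big(2G\cdot\nabla v+v\div G\big)\\
  =\int\Big(2\sum_{j,l}\partial_jG_l\,\Re(\partial_j\bar v\,\partial_lv)
   +\frac12\,\nabla\div G\cdot\nabla|v|^2+V\div(G|v|^2)\Big).
\end{multline}
No derivative of~$V$ is taken here.

\subsubsection*{$\bullet$ Stationary identities.}
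Take $G=\xi_R\,x$ in \eqref{master}. Since $rF\in L^2(\R^n)$ and $rV$ is bounded,
dominated convergence as $R\to\infty$ gives \eqref{id:virial}.

For bounded Lipschitz~$\omega$, identity \eqref{id:sym} follows by testing the
equation with~$\omega v$. The choice $\omega=\min\{r,R\}^2$ gives
\begin{equation*}
  \|\min\{r,R\}\nabla v\|^2\leq C\,\|rv\|\,\big(\|rF\|+\|rv\|+\|\nabla v\|\big),
\end{equation*}
so $r|\nabla v|\in L^2(\R^n)$. For a general~$\omega$, we use $\xi_R\,\omega$ and
let $R\to\infty$.

\subsubsection*{$\bullet$ Time-dependent identities.}
Let $\psi\in H^2(\R^n)$ and let $\omega$ be real, bounded and Lipschitz.
The equation $i\partial_tu=Hu$ gives
\begin{equation}\label{mass}
  \int\omega\,\partial_t|u|^2=2\int\nabla\omega\cdot\Im(\bar u\nabla u).
\end{equation}
Conservation of energy implies $\|\nabla u\|\leq C\|\psi\|_{H^1}$. Taking
$\omega=\min\{r,R\}^2$ and letting $R\to\infty$, we obtain \eqref{moment}.

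Under the hypotheses of Lemma~\ref{lem:time}, $u\in C^1(\R;H^2(\R^n))$.
For $G$ as in \eqref{master},
\begin{equation}\label{momentum}
\begin{aligned}
  \int G\cdot\partial_t\Im(\bar u\nabla u)
  &=\Im\int\partial_t\bar u\,\big(2G\cdot\nabla u+u\div G\big)\\
  &=\Re\int\overline{Hu}\,\big(2G\cdot\nabla u+u\div G\big),
\end{aligned}
\end{equation}
and the last expression is given by \eqref{master} with $\lambda=0$.

Now let $\omega:=f(s)$ and $G:=g(s)\,x/r$. Since $g(0)=0$ and $g'$ is bounded and
Lipschitz, the first and second derivatives of~$G$ are bounded. We apply
\eqref{mass} and \eqref{momentum} to $\xi_R\,\omega$ and $\xi_R\,G$, and integrate
over a compact interval of positive times. All integrands are dominated by
$C(\jx^2|u|^2+|\nabla u|^2)$, which is integrable by \eqref{moment}.
The cut-off can therefore be removed. It remains to insert
\begin{gather*}
  t\,\partial_ts=-s,\qquad\partial_rs=\frac1{2kt},\qquad
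  \div G=\frac{d(s)}{2kt},\\
  \sum_{j,l}\partial_jG_l\,\Re(\partial_j\bar u\,\partial_lu)
  =\frac1{2kt}\Big(g'\,|\partial_ru|^2+\frac gs\,|\nabla_{\!\perp}u|^2\Big),
\end{gather*}
which gives \eqref{id:time}.
\qed

\begin{thebibliography}{99}
\small

\bibitem{Agmon70} S.~Agmon, \emph{Lower bounds for solutions of Schr\"odinger
equations}, J. Analyse Math. \textbf{23} (1970), 1--25.

\bibitem{Agmon75} S.~Agmon, \emph{Spectral properties of Schr\"odinger operators
and scattering theory}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. \textbf{2} (1975), 151--218.

\bibitem{AH} S.~Agmon and L.~H\"ormander, \emph{Asymptotic properties of solutions
of differential equations with simple characteristics}, J. Analyse Math.
\textbf{30} (1976), 1--38.

\bibitem{ABG} W.~O. Amrein, A.~Boutet de Monvel and V.~Georgescu,
\emph{$C_0$-groups, commutator methods and spectral theory of $N$-body
Hamiltonians}, Birkh\"auser, 1996.

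\bibitem{AE} F.~V. Atkinson and W.~N. Everitt, \emph{Bounds for the point spectrum
for a Sturm--Liouville equation}, Proc. Roy. Soc. Edinburgh Sect. A \textbf{80}
(1978), 57--66.

\bibitem{AHK} S.~Avramska-Lukarska, D.~Hundertmark and H.~Kova\v{r}\'ik,
\emph{Absence of positive eigenvalues of magnetic Schr\"odinger operators},
Calc. Var. Partial Differential Equations \textbf{62} (2023), 63.

\bibitem{deBruijn} N.~G. de Bruijn, \emph{Inequalities concerning polynomials in
the complex domain}, Indag. Math. \textbf{9} (1947), 591--598.

\bibitem{CK} L.~Cossetti and D.~Krej\v{c}i\v{r}\'ik, \emph{Absence of eigenvalues of
non-self-adjoint Robin Laplacians on the half-space}, Proc. Lond. Math. Soc.
\textbf{121} (2020), 584--616.

\bibitem{Denisov04} S.~A. Denisov, \emph{Absolutely continuous spectrum of
multidimensional Schr\"odinger operator}, Int. Math. Res. Not. (2004), no.~74, 3963--3982.

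\bibitem{Denisov08} S.~A. Denisov, \emph{Schr\"odinger operators and associated
hyperbolic pencils}, J. Funct. Anal. \textbf{254} (2008), 2186--2226.

\bibitem{Eidus} D.~M. Eidus, \emph{On the principle of limiting absorption},
Mat. Sb. \textbf{57} (1962), 13--44.

\bibitem{Enss} V.~Enss, \emph{Asymptotic completeness for quantum mechanical
potential scattering. I}, Comm. Math. Phys. \textbf{61} (1978), 285--291.

\bibitem{FKV} L.~Fanelli, D.~Krej\v{c}i\v{r}\'ik and L.~Vega, \emph{Spectral
stability of Schr\"odinger operators with subordinated complex potentials},
J. Spectr. Theory \textbf{8} (2018), 575--604.

\bibitem{FS} R.~L. Frank and B.~Simon, \emph{Eigenvalue bounds for Schr\"odinger
operators with complex potentials. II}, J. Spectr. Theory \textbf{7} (2017), 633--658.

\bibitem{FH} R.~Froese and I.~Herbst, \emph{Exponential bounds and absence of
positive eigenvalues for $N$-body Schr\"odinger operators}, Comm. Math. Phys.
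\textbf{87} (1982), 429--447.

\bibitem{GJ} S.~Gol\'enia and T.~Jecko, \emph{Weighted Mourre's commutator theory,
application to Schr\"odinger operators with oscillating potential},
J. Operator Theory \textbf{70} (2013), 109--144.

\bibitem{Graf} G.~M. Graf, \emph{Asymptotic completeness for $N$-body short-range
quantum systems: a new proof}, Comm. Math. Phys. \textbf{132} (1990), 73--101.

\bibitem{Hormander} L.~H\"ormander, \emph{The analysis of linear partial
differential operators II}, Springer, 1983.

\bibitem{IS} T.~Ikebe and Y.~Saito, \emph{Limiting absorption method and absolute
continuity for the Schr\"odinger operator}, J. Math. Kyoto Univ. \textbf{12}
(1972), 513--542.

\bibitem{IoS} A.~D. Ionescu and W.~Schlag, \emph{Agmon--Kato--Kuroda theorems for a
large class of perturbations}, Duke Math. J. \textbf{131} (2006), 397--440.

\bibitem{Kato} T.~Kato, \emph{Growth properties of solutions of the reduced wave
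equation with a variable coefficient}, Comm. Pure Appl. Math. \textbf{12} (1959), 403--425.

\bibitem{Kiselev} A.~Kiselev, \emph{Imbedded singular continuous spectrum for
Schr\"odinger operators}, J. Amer. Math. Soc. \textbf{18} (2005), 571--603.

\bibitem{KT} H.~Koch and D.~Tataru, \emph{Carleman estimates and absence of
embedded eigenvalues}, Comm. Math. Phys. \textbf{267} (2006), 419--449.

\bibitem{Liu} W.~Liu, \emph{The asymptotical behaviour of embedded eigenvalues for
perturbed periodic operators}, Pure Appl. Funct. Anal. \textbf{4} (2019), 589--602.

\bibitem{Morawetz} C.~S. Morawetz, \emph{Time decay for the nonlinear Klein--Gordon
equation}, Proc. Roy. Soc. London Ser. A \textbf{306} (1968), 291--296.

\bibitem{Mourre} E.~Mourre, \emph{Absence of singular continuous spectrum for
certain self-adjoint operators}, Comm. Math. Phys. \textbf{78} (1981), 391--408.

\bibitem{vNW} J.~von Neumann and E.~Wigner, \emph{\"Uber merkw\"urdige diskrete
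Eigenwerte}, Phys. Z. \textbf{30} (1929), 465--467.

\bibitem{Perelman} G.~Perelman, \emph{Stability of the absolutely continuous
spectrum for multidimensional Schr\"odinger operators}, Int. Math. Res. Not.
(2005), no.~37, 2289--2313.

\bibitem{Remling} C.~Remling, \emph{The absolutely continuous spectrum of
one-dimensional Schr\"odinger operators with decaying potentials},
Comm. Math. Phys. \textbf{193} (1998), 151--170.

\bibitem{Simon69} B.~Simon, \emph{On positive eigenvalues of one-body
Schr\"odinger operators}, Comm. Pure Appl. Math. \textbf{22} (1969), 531--538.

\bibitem{Simon2000} B.~Simon, \emph{Schr\"odinger operators in the twenty-first
century}, Mathematical Physics 2000, Imperial College Press, 2000, 283--288.

\bibitem{SimonKato} B.~Simon, \emph{Tosio Kato's work on non-relativistic quantum
mechanics}, arXiv:1711.00528.

\end{thebibliography}

\end{document}
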